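\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\cT{\mathcal T}
\newcommand\cR{\mathcal R}
\newcommand\Real{\mathbb R}
\newcommand\One{\mathbf 1}
\newcommand\Norm[1]{\|#1\|}
\newcommand\Loc[1]{[#1]}
\newcommand\Var{\operatorname{Var}}
\newcommand\arsinh{\operatorname{arsinh}}

\title{Local sampling of the hard-core model at polynomial cost\\
near the uniqueness threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Below the uniqueness threshold $\lambda_c$, a spin of the hard-core
model can be sampled exactly after inspecting a small part of the
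graph. We determine, up to the exponent, how the cost of doing so grows
near the threshold. At fugacity $\lambda=(1-\delta)\lambda_c$, an
expected number $\lambda(2/\delta)^{C}$ of probes suffices, where $C$
is an absolute constant, and $\Omega(\lambda/\delta)$ probes are
necessary. The main step holds at the threshold as well: for all
$\lambda\le\lambda_c$, marginals and the free energy can be estimated
to relative error $\varepsilon$ with $\varepsilon^{-C}$ probes,
whatever the size and the maximum degree of the graph.
\end{abstract}

\section*{Introduction}

The hard-core model on a graph gives each independent set $I$ a
probability proportional to $\lambda^{|I|}$. On graphs of maximum
degree $\Delta\ge3$, approximate sampling is intractable, unless
$\mathrm{NP}=\mathrm{RP}$, when $\lambda$ exceeds
\[
\lambda_c=\frac{(\Delta-1)^{\Delta-1}}{(\Delta-2)^{\Delta}}\,,
\]
see~\cite{Sly10,SS14}. For $\lambda=(1-\delta)\lambda_c$ with
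$\delta\ge0$, three families of algorithms are relevant here.
\begin{itemize}
\item \emph{Markov chains} sample in nearly linear time for fixed
  $\delta>0$~\cite{AJKPV21} and in polynomial time for
  $\delta=0$~\cite{CCYZ24}. Below the threshold they can be turned into
  exact samplers~\cite{GLMP24}. They work on the whole graph, even when
  a single spin is wanted.
\item \emph{Correlation decay} algorithms, introduced by
  Weitz~\cite{Wei06}, estimate one marginal by truncating a tree
  recursion. They reach accuracy $\varepsilon$ at cost
  $(1/\varepsilon)^{O(\log\Delta/\delta)}$. For $\delta=0$ correlations
  decay only polynomially, and the truncated tree has size exponential
  in a power of $1/\varepsilon$.
\item \emph{Local samplers} produce one exact spin by a randomized
  recursion~\cite{AJ22,LWY25}. The sampler of Anand and Jerrum takes
  constant expected time for $\lambda<1/(\Delta-1)$, and Chen, Chen,
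  Liu and Zhang raised the question of reaching
  $\lambda_c$~\cite{CCLZ26}. Two recent preprints answer it.
  In~\cite{PMS26} the expected time is constant for each fixed degree
  and rational fugacity below the threshold. In~\cite{ELS26} it is
  $O_\delta(1)$ for fixed $\delta>0$, independently of $\Delta$.
\end{itemize}

These last two results are the closest to ours, and both treat $\delta$
as a constant. The correlation length is of order $1/\delta$, so a
recursion that loses a constant factor at each level has cost
exponential in $1/\delta$. The problem we settle is whether locality
has such a price, or whether local algorithms remain polynomial as one
approaches the threshold, as Markov chains do. We know of no earlier
local sampler with cost polynomial in $1/\delta$, and of no earlier
local estimator with cost polynomial in $1/\varepsilon$ at $\lambda_c$.

\paragraph*{Contents}
We prove that local algorithms remain polynomial. The algorithms access
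the graph by \emph{probes}, which ask for the $i$th neighbour of a
vertex or whether two vertices are adjacent.

Our first result, Theorem~\ref{th:inference}, holds for all
$\lambda\le\lambda_c$. It estimates a marginal, or the logarithm of the
partition function, to relative error $\varepsilon$ with
$\varepsilon^{-C}$ probes. The exponent does not depend on $\Delta$ or
$\lambda$. The proof damps Weitz's recursion and then removes the
damping gradually by Newton steps, each evaluated by a killed random
walk. It rests on the fact that the margin by which the recursion
contracts is a smooth nonnegative function, so that its differential is
small wherever the margin is small.

Our second result, Theorem~\ref{th:sampler}, turns this estimator into
an exact sampler that makes $\lambda(2/\delta)^C$ probes on average.
Since $\lambda=O(1/\Delta)$, this bound decreases with the degree. With
neighbour probes alone, the cost is $(2/\delta)^C$.
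Theorem~\ref{th:lower} gives the lower bound $\Omega(\lambda/\delta)$,
and shows that no exact sampler has bounded expected cost at
$\lambda_c$. We have not tried to make $C$ small.

\paragraph*{Notations}
We set $d=\Delta-1\ge2$ and $\lambda=(1-\delta)\lambda_c$ with
$0\le\delta<1$. Note that $e<d\lambda_c\le8$, so $\lambda\le4$. The
letters $c$ and $C$ stand for positive absolute constants that may
change between occurrences, and the constants in $O(\cdot)$ are
absolute too. We write $\Norm\cdot$ for the supremum norm, $\One$ for
the constant function $1$, and $Df(y)[a]$, $D^2f(y)[a,b]$ for
differentials. For a graph $H$ and a vertex $v$, we write $Z(H)$ for
the partition function and $\pi(H,v)$ for the probability that $v$ is
occupied. A \emph{$p$-coin} is a random bit of mean $p$.

\section{The hard-core recursion}

\subsection{Weitz's tree}

Let $G$ be a graph on $\{1,\dots,n\}$ of maximum degree at most
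$\Delta$. Let $H$ be an induced subgraph, membership in which can be
tested without probes, and let $v_0$ be a vertex of $H$.

A \emph{node} of depth $j$ is a sequence $(v_0,\dots,v_j)$ in which
$v_{i+1}$ is a neighbour of $v_i$ in $H_i$. Here $H_0=H$, and $H_{i+1}$
is $H_i$ without $v_i$ and without the neighbours of $v_i$ that are
smaller than $v_{i+1}$. The nodes form a finite tree with root
$o=(v_0)$. We write $\cT$ for the set of nodes other than $o$, and
$u\prec v$ when $u$ is a child of $v$. A node of $\cT$ has at most $d$
children.

Each node has $\Delta$ \emph{slots}. Slot $i$ holds the child obtained
by appending the $i$th neighbour of $v_j$ in $G$, and is empty if there
is no such child. Opening a slot at depth $j$ takes one neighbour probe
and at most $j$ adjacency probes. Functions on $\cT$ are given the
value $0$ on empty slots.

For a node $v=(v_0,\dots,v_j)$, let $R_v$ be the odds
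$\pi(H_j,v_j)/(1-\pi(H_j,v_j))$. Weitz's recursion~\cite{Wei06} states
that
\[
R_v=\lambda\prod_{u\prec v}(1+R_u)^{-1}\,.
\]
We use the coordinate $x_v=\sqrt d\,\arsinh\sqrt{R_v}$, a rescaling of
the potential of Li, Lu and Yin~\cite{LLY13}. Define
\[
\varphi(t)=d\ln\cosh(t/\sqrt d)\,,\qquad
\psi(s)=\sqrt d\,\arsinh(\sqrt\lambda\,e^{-s})\,,
\]
and, for $y\in\Real^\cT$,
\[
S_v(y)=\frac1d\sum_{u\prec v}\varphi(y_u)\,,\qquad
\Phi_v(y)=\psi(S_v(y))\,.
\]
Then $R_v=\lambda e^{-2S_v(x)}$ at every node. By induction on the
height, $x$ is the unique fixed point of
$\Phi:\Real^\cT\to\Real^\cT$. We have $0\le\Phi_v\le\sqrt8$ and
$0\le S_o(x)\le6$.

The functions $\varphi$ and $\psi$ obey bounds that are independent of
$d$ and $\lambda$. On the real line, $0\le\varphi(t)\le t^2/2$,
$|\varphi'(t)|\le|t|$, $|\varphi''|\le1$ and $|\varphi'''|\le2$. Both
functions are analytic on the strip $|\operatorname{Im}|\le1/2$. There
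$|\varphi(t)|\le|t|^2$, because $|\cosh(t/\sqrt d)|^2\ge1/2$. Also
$|\psi(s)|\le\sqrt8\,e^{-\operatorname{Re}s}$, because
$|\arsinh w|\le|w|$ when $|\arg w|\le\pi/4$. Cauchy's estimates then
bound their derivatives.

\subsection{The margin of contraction}

For $v\in\cT$ and $u\prec v$, set
\[
w_{vu}(y)=-\frac{\partial\Phi_v}{\partial y_u}(y)
=\frac1d\,|\psi'(S_v(y))|\,\varphi'(y_u)\,,\qquad
\kappa_v(y)=1-\sum_{u\prec v}w_{vu}(y)=1+D\Phi_v(y)[\One]\,.
\]
We call $\kappa_v$ the \emph{margin}. Let
$x_*=\sqrt d\,\arsinh(1/\sqrt{d-1})\in[1,\sqrt2]$; this is the fixed
point of the recursion on the $d$-ary tree at $\lambda_c$. The next
lemma is the usual contraction estimate, with a term that records the
distance to $x_*$.

\begin{lemma}\label{lem:margin}
There is an absolute constant $c_1\in(0,1]$ such that, for all
$y\in\Real^\cT$ and $v\in\cT$,
\[
1-\sum_{u\prec v}|w_{vu}(y)|\ge c_1\big(\delta+(\Phi_v(y)-x_*)^2\big)\,.
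\]
In particular $\Phi$ is $(1-c_1\delta)$-Lipschitz and
$0\le\kappa_v\le2$.
\end{lemma}

\begin{proof}
Write $S=S_v(y)$, $R=\lambda e^{-2S}$, $\zeta=1/((d-1)R)$ and
$\alpha=(d-1)/d$. Then $e^{-2S}=\alpha^d/((1-\delta)\zeta)$, and hence
$\zeta\ge\alpha^d\ge1/4$. We have
\[
|w_{vu}(y)|=\sqrt{\frac R{1+R}}\,\sqrt{1-e^{-2\varphi(y_u)/d}}\,.
\]
Let $A=\sum_u|w_{vu}(y)|$. The function $q\mapsto\sqrt{1-e^{-q}}$ is
concave. Padding the sum with zeros to $d$ terms, we get
\[
A^2\le\frac{dR}{1+R}\cdot d\,(1-e^{-2S/d})\,.
\]
The first factor equals $1/(1+\alpha(\zeta-1))$. Since
$e^{-2S/d}\ge\alpha\big(1-\frac1d\ln((1-\delta)\zeta)\big)$, the second
is at most $1+\alpha\ln\zeta-\alpha\delta$. Therefore
\[
1-A^2\ge\frac{\delta+\zeta-1-\ln\zeta}{2\max(1,\zeta)}
\ge c\big(\delta+\min(1,(\zeta-1)^2)\big)\,.
\]
We conclude using $1-A\ge(1-A^2)/2$ and
$|\Phi_v(y)-x_*|\le\sqrt2\,|\zeta^{-1/2}-1|\le C\min(1,|\zeta-1|)$.
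\end{proof}

Let $\Norm a_v=\big(\frac1d\sum_{u\prec v}a_u^2\big)^{1/2}$, so that
$\Norm a_v\le\Norm a$ for $v\in\cT$. The last estimate below is an
instance of Glaeser's inequality~\cite{Gla63}.

\begin{lemma}\label{lem:smooth}
If $v\in\cT$ and $\Norm y_v\le4$, then
\[
|D^2\Phi_v(y)[a,b]|\le C\Norm a_v\Norm b_v\,,\quad
|D^2\kappa_v(y)[a,a]|\le C\Norm a_v^2\,,\quad
|D\kappa_v(y)[a]|\le C\sqrt{\kappa_v(y)}\,\Norm a_v\,.
\]
Consequently $\sqrt{\kappa_v}$ is $C$-Lipschitz on this ball.
\end{lemma}

\begin{proof}
We have $\kappa_v=1+\psi'(S_v)\,U$ with
$U(y)=\frac1d\sum_{u\prec v}\varphi'(y_u)$. On the ball
$\Norm y_v\le5$, the functions $S_v$ and $U$ and their first two
differentials are bounded with respect to $\Norm\cdot_v$. This follows
from the Cauchy--Schwarz inequality and the bounds on $\varphi$. The
first two estimates therefore hold on this larger ball.

Now let $\Norm y_v\le4$ and $\Norm a_v=1$. For $|t|\le1$ we have
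\[
0\le\kappa_v(y+ta)\le\kappa_v(y)+t\,D\kappa_v(y)[a]+Ct^2\,.
\]
If $\kappa_v(y)>0$, take $t=\pm\sqrt{\kappa_v(y)/2}$. Otherwise let $t$
tend to $0$ from both sides.
\end{proof}

\section{Computing with unbiased estimators}

Our procedures are made of \emph{steps}. A step opens a slot, performs
an operation on real numbers, makes a random draw from a known law, or
reads a constant that depends only on the parameters and not on the
graph.\footnote{This idealized model serves for bookkeeping. The bounds
on probes do not depend on it.}

A \emph{$(B,T)$-estimator} of a number $a$ is a procedure whose output
lies in $[-B,B]$ and has mean $a$, and which takes at most $T$ steps on
average; we always assume $T\ge1$. Every call uses fresh randomness. So
if a procedure makes $N$ calls on average, each taking at most $T$ steps
on average, these calls take at most $NT$ steps on average.

\subsection{Coins and analytic functions}

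We need one result on Bernoulli factories~\cite{KO94}.

\begin{theorem}[Huber~\cite{Hub16}]\label{th:huber}
For $K>1$ and $0<\eta<1$ there is an algorithm that turns independent
$p$-coins, for an unknown $p$ with $Kp\le1-\eta$, into a $Kp$-coin. It
uses at most $9.5K/\eta$ coins on average.
\end{theorem}

This algorithm takes a bounded number of further steps per coin.

\begin{lemma}\label{lem:coin}
Let $a$ have a $(B,T)$-estimator, with $B\ge2$, and let
$0<\eta\le1/2$.
\begin{enumerate}
\item If $\eta\le a\le1-\eta$, an $a$-coin can be produced in
  $C(B/\eta)^2T$ steps on average.
\item If $|a|\le1-\eta$, then $a$ has a $(1,C(B/\eta)^2T)$-estimator.
\item If $|a|\le B'/2$ with $B'\ge1$, then $a$ has a
  $(B',CB^2T)$-estimator.
\end{enumerate}
\end{lemma}

\begin{proof}
One call gives a coin of bias $(B-a)/(2B)$. Theorem~\ref{th:huber} with
$K=2$ and slack $\eta/B$ gives a $(1-a/B)$-coin, hence an $(a/B)$-coin.
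A second application with $K=B$ gives an $a$-coin. For~(2), apply~(1) to
$(1+a)/2$. For~(3), apply~(2) to $a/B'$.
\end{proof}

We refer to~(3) as \emph{renormalization}. Nacu and Peres showed that
analytic functions have fast factories~\cite{NP05}. We need a version
with uniform constants.

\begin{lemma}\label{lem:analytic}
Let $B,M\ge2$ and $0<r\le1/2$. Let $I\subseteq[-B,B]$ be a closed
interval of length at least $1$. Let $f$ be real on $I$, and analytic
and bounded by $M$ on the complex $r$-neighbourhood of $I$. If $a\in I$
has a $(B,T)$-estimator, then $f(a)$ has a $(K,KT)$-estimator with
$K=(BM/r)^C$.
\end{lemma}

\begin{proof}
After an affine change of variable and a renormalization, we may assume
that $I=[-1,1]$, that the neighbourhood has radius $r/B$, and that $a$
has a $(2,T_1)$-estimator with $T_1=CB^2T$.

The Chebyshev polynomials satisfy $|C_j(a)|\le1$ and
\[
C_{2j}(a)=2C_j(a)^2-1\,,\qquad C_{2j+1}(a)=2C_j(a)C_{j+1}(a)-a\,.
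\]
Evaluate these identities with independent estimators, and renormalize
after each use. Each doubling of the index multiplies the cost by a
constant. So $C_j(a)$ has a $(2,(j+2)^CT_1)$-estimator.

With $\varrho=1+r/B$ we have $f=\sum_jf_jC_j$, where
$|f_j|\le2M\varrho^{-j}$ \cite[Theorem~8.1]{Tre13}. Draw $j$ with
probability $q_j=(1-\varrho^{-1})\varrho^{-j}$, and output $f_j/q_j$
times an estimate of $C_j(a)$. The output is bounded by $8BM/r$, and
$\sum_jq_j(j+2)^C$ is polynomial in $B/r$.
\end{proof}

We fix a large absolute constant $B_0$. A number \emph{has cost $T$} if
it has a $(B_0,T)$-estimator. A function on $\cT$ has cost $T$ if one
procedure, given any node, is such an estimator of the value at that
node.

We shall use the following \emph{closure principle}. Consider an
expression of fixed size, built from numbers of cost $T$ and bounded
known constants by
\begin{itemize}
\item sums and products;
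\item $\varphi$, $\psi$ and their derivatives, or other functions to
  which Lemma~\ref{lem:analytic} applies with absolute constants;
\item sums $\frac1d\sum_{u\prec v}$ and integrals over $[0,1]$.
\end{itemize}
Such an expression has an estimator that is bounded by $C$ and makes
$C$ calls on average. Indeed, products are estimated by independent
calls, sums over children by opening a uniform slot, and integrals by
drawing a uniform point. If the value is at most $B_0/2$ in modulus,
renormalization shows that it has cost $CT$. All the values to which we
apply this are bounded \emph{a priori} by absolute constants, and $B_0$
is chosen accordingly. For instance, if $y$ has cost $T$, then
$\Phi(y)$ has cost $CT$.

\subsection{Random children and linear equations}

Let $0\le y\le4$ and $0<\nu\le1/2$. Write $w_{vi}$ for $w_{vu}(y)$ if
slot $i$ of $v$ holds $u$, and set $w_{vi}=0$ if it is empty. These
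weights are nonnegative, so
\begin{equation}\label{eq:kernel}
P_v(i)=\frac{w_{vi}+\nu/\Delta}{1-\kappa_v(y)+\nu}
\end{equation}
is a probability distribution on the slots of $v$. For a function $a$
on $\cT$, we write $(Pa)_v$ and $\Var_v(a)$ for its mean and variance
under $P_v$.

\begin{lemma}\label{lem:kernel}
If $y$ has cost $T$, one can sample from $P_v$ in $\nu^{-C}T$ steps on
average.
\end{lemma}

\begin{proof}
We use rejection sampling, as in the Bernoulli race of~\cite{DHKN21}.
The number $\Delta w_{vi}+\nu$ has cost $CT$ and lies in $[\nu,K]$ for
an absolute constant $K$. Draw a uniform slot $i$, and accept it with
probability $(\Delta w_{vi}+\nu)/(2K)$ using Lemma~\ref{lem:coin}.
Repeat until a slot is accepted. This takes at most $2K/\nu$ trials on
average.
\end{proof}

Linear equations are solved by random walks, following von Neumann and
Ulam~\cite{FL50}.

\begin{lemma}\label{lem:linear}
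Let $0<\eta\le1/2$. Let $r:\cT\to\Real$ and $\rho:\cT\to[\eta,1]$ have
cost $T$, and assume that $P$ can be sampled in $T$ steps on average.
If the solution of $a=r-(1-\rho)Pa$ satisfies $\Norm a\le1$, then it
has cost $\eta^{-C}T$.
\end{lemma}

\begin{proof}
At node $v$, with probability $\eta/2$, output $2/\eta$ times an
estimate of $r_v$. Otherwise, use Lemma~\ref{lem:coin} to draw an
estimate $\chi\in[-1,1]$ of
$(1-\rho_v)/(1-\eta/2)\in[0,1-\eta/2]$. Then draw a slot from $P_v$,
and output $-\chi$ times the result of a recursive call there ($0$ if
the slot is empty). By induction on the height, the mean is $a_v$. The
output is bounded by $2B_0/\eta$, and at most $2/\eta$ nodes are
visited on average. It remains to renormalize.
\end{proof}

\section{Marginals up to the threshold}

Until Section~\ref{sec:inference} we assume
$\lambda_c/2\le\lambda\le\lambda_c$, so that $d\lambda\ge1$.

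\subsection{Outline of the construction}

For $0<\gamma<1$, the \emph{damped recursion}
\[
\Phi^\gamma=(1-\gamma)\Phi+\gamma x_*
\]
is $(1-\gamma)$-Lipschitz. We say that $y$ is \emph{$\gamma$-good} if
$\Norm{\Phi^\gamma(y)-y}\le\gamma^2$. We shall turn a $\gamma$-good
function into a $\gamma'$-good one, with
\[
\gamma'=\gamma^{21/20}\,,
\]
while multiplying the cost by $\gamma^{-C}$. When this is repeated,
$\ln(1/\gamma)$ grows geometrically, so the product of all these factors
is polynomial in the last value of $1/\gamma$.

The new function will be $y+e$, and we find $e$ in two stages. First we
pretend that $e$ takes its mean value on all the children of a node.
The equation then involves a function of one variable at each node. We
solve it by $O(\log(1/\gamma))$ Newton steps, arranged so that each
multiplies the cost by a \emph{constant}. Next we account for the
fluctuations of $e$ among siblings. Up to signs, $e$ is nearly a
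martingale along a random branch, so its variances have a small sum.
Seven further steps, each multiplying the cost by $\gamma^{-C}$, are
then enough.

Linearizing a smooth recursion at a cruder estimate is also the idea of
the planning algorithm of~\cite{GDMMV19}. Calling accurate estimators
less often than crude ones is the principle of multilevel Picard
iteration~\cite{EHJK21}. The difficulty here is to control the cost
when the contraction degenerates.

\subsection{The scalar equation}

Fix $\gamma\le\gamma_0$, where $\gamma_0$ is an absolute constant
chosen small enough after all the others. Fix a $\gamma$-good function
$y$ of cost $T$.

We have $\Norm y\le3$, hence $S_v(y)\le9/2$. As $d\lambda\ge1$, both
$\Phi_v(y)$ and $|\psi'(S_v(y))|$ are at least $c$. It follows that
\begin{equation}\label{eq:lower}
c\le y_v\le3\qquad\text{and}\qquad w_{vu}(y)\ge c/d\,.
\end{equation}
Let $P$ be the kernel~\eqref{eq:kernel} for this $y$ and
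$\nu=\gamma^2$. It can be sampled in $T_P=\gamma^{-C}T$ steps on
average.

At each node $v\in\cT$ define two functions of a real variable,
\[
g_v(t)=\Phi_v(y+t\One)-x_*\,,\qquad k_v(t)=\kappa_v(y+t\One)\,.
\]
We usually omit $v$; formulas are then meant at every node. By
\eqref{eq:lower} and Lemmas~\ref{lem:margin} and~\ref{lem:smooth},
there is an absolute constant $c_2>0$ such that, for $|t|\le c_2$,
\begin{equation}\label{eq:scalar}
g'=k-1\,,\qquad0\le k\le1\,,\qquad|g|+|k'|\le C\sqrt k\,,\qquad|k''|\le C\,.
\end{equation}
The \emph{scalar residual} of a function $e$ at damping $\beta$ is
\[
M_\beta(e)=(1-\beta)\,g(Pe)+x_*-y-e\,.
\]
Note that $M_\gamma(0)=\Phi^\gamma(y)-y$.

\begin{lemma}\label{lem:scalar}
There is a function $e^0$ of cost $\gamma^{-C}T$ such that
$\Norm{e^0}\le C\sqrt\gamma$ and $\Norm{M_{\gamma'}(e^0)}\le\gamma^2$.
\end{lemma}

\begin{proof}
Let $\theta\le1/2$ be a small absolute constant, fixed below, and take
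$\gamma_0\le\theta^2$. A \emph{state} is a pair $(e,\beta)$ with
$\Norm e\le c_2$ and $\gamma'\le\beta\le\gamma$. To a state we attach
the following functions on $\cT$:
\begin{gather*}
t=Pe\,,\qquad s=\sqrt{k(t)+\beta}\,,\qquad p=(1-\theta)s^2\,,\\
\tau=\frac{\sqrt\beta}s\,,\qquad X=\frac{g(t)}s\,,\qquad
Y=\frac{k'(t)}s\,,\qquad h=\frac{M_\beta(e)}{\sqrt\beta\,s^2}\,.
\end{gather*}
We have $\gamma'/2\le p\le1-\theta/2$ and $0<\tau\le1$.
By~\eqref{eq:scalar}, $|X|$ and $|Y|$ are at most $C$. The initial
state is $(0,\gamma)$, for which $\Norm h\le\sqrt\gamma\le\theta$.

\medskip\noindent\emph{One move.}
Assume that $\Norm h\le\mu\le\theta$, and let
$\omega\in[1-\theta^2,1]$ satisfy $\omega\beta\ge\gamma'$. Let $z$ be
the solution of
\begin{equation}\label{eq:walk}
z=p\,\frac h{1-\theta}-(1-p)\,Pz\,.
\end{equation}
By induction on the height, $\Norm z\le2\mu$. The next state is
\[
e^+=e+\sqrt\beta\,z\,,\qquad\beta^+=\omega\beta\,;
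\]
we check below that $\Norm{e^+}\le c_2$. Put $\bar z=Pz$ and
$b=\sqrt\beta\,\bar z$, so that $t^+=t+b$ and $b/s=\tau\bar z$.
Taylor's formula gives
\begin{align*}
g(t+b)&=g(t)+bI_1\,,&
k(t+b)&=k(t)+k'(t)b+b^2I_3\,,\\
k'(t+b)&=k'(t)+bI_2\,,&
g(t+b)&=g(t)+(k(t)-1)b+\tfrac12k'(t)b^2+b^3I_4\,.
\end{align*}
Here $I_1=\int_0^1g'(t+\xi b)\,d\xi$, and $I_2$, $I_3$, $I_4$ are the
integrals of $k''(t+\xi b)$ against $1$, $1-\xi$ and $(1-\xi)^2/2$
respectively. All four are bounded by $C$.

Equation~\eqref{eq:walk} says that
$\sqrt\beta\,z=M_\beta(e)-(1-p)b$. Substituting, we find
\[
M_{\beta^+}(e^+)=\big(\theta s^2-\beta k(t)\big)b
+(1-\beta)\big(\tfrac12k'(t)b^2+b^3I_4\big)+(1-\omega)\beta\,g(t+b)\,.
\]
Hence, with $m=(s^+/s)^2$,
\begin{equation}\label{eq:update}
\begin{aligned}
m&=1+Y\tau\bar z+\tau^2\big(\bar z^2I_3-(1-\omega)\big)\,,\qquad p^+=mp\,,\\
\tau^+&=\frac{\sqrt\omega\,\tau}{\sqrt m}\,,\qquad
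X^+=\frac{X+\tau\bar zI_1}{\sqrt m}\,,\qquad
Y^+=\frac{Y+\tau\bar zI_2}{\sqrt m}\,,\\
h^+&=\frac{(\theta-\tau^2k(t))\bar z
+(1-\beta)\tau\bar z^2(Y/2+\tau\bar zI_4)
+(1-\omega)\tau(X+\tau\bar zI_1)}{\sqrt\omega\,m}\,.
\end{aligned}
\end{equation}
Observe that $0\le\tau^2k(t)\le\beta\le\theta$. With constants that do
not depend on $\theta$, we first get $|m-1|\le C\theta$. Once this is
at most $1/2$, we get $\Norm{h^+}\le C(\theta\mu+1-\omega)$. We fix
$\theta$ so small that
\[
\tfrac12\le m\le\tfrac32\,,\qquad\Norm{h^+}\le\theta\,,\qquad
\text{and}\quad\Norm{h^+}\le\mu/2\ \text{ if }\omega=1\,.
\]

\medskip\noindent\emph{The sequence of moves.}
We make moves with $\omega=1-\theta^2$, shortening the last one so as
to reach $\beta=\gamma'$ exactly. We then make moves with $\omega=1$
until the bound $\mu$ is at most $\gamma^2$. There are
$O(\log(1/\gamma))$ moves in all. The increments of $e$ are bounded by
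two geometric series, whose sum is at most
$(4/\theta+4\theta)\sqrt\gamma$. So $\Norm e\le C\sqrt\gamma\le c_2$
throughout. The final function $e^0$ satisfies
$\Norm{M_{\gamma'}(e^0)}\le\gamma^2$.

\medskip\noindent\emph{The cost.}
Let $W\ge2T_P/\gamma'$, so that $T_P\le pW$. Say that a state has
\emph{price} $W$ if
\begin{enumerate}
\item the functions $e$, $t$, $\tau$, $X$, $Y$ and $h$ have cost $W$;
\item at each node $v$, a $p_v$-coin can be produced in $p_vW$ steps on
  average.
\end{enumerate}
The initial state has price $\gamma^{-C}T$. To see this, apply
Lemma~\ref{lem:analytic} to $\xi\mapsto\xi^{-1/2}$ on $[\gamma,2]$ to
estimate $1/s$. Then form the required products, and use
Lemma~\ref{lem:coin} to renormalize them and to obtain the coin. It
remains to show that a move multiplies the price by a constant.

To estimate $z_v$, flip the $p_v$-coin. On heads, output an estimate of
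$h_v/(1-\theta)$. On tails, draw a slot from $P_v$ and output the
opposite of a recursive estimate there ($0$ if the slot is empty).
By~\eqref{eq:walk} this is unbiased, and it is bounded by $2B_0$. Apart
from the recursive call, it takes at most $Cp_vW$ steps on average. The
recursive call has probability at most $1-p_v$. By induction on the
height, the whole procedure takes at most $CW$ steps on average. So $z$
and $\bar z$ have cost $CW$.

The closure principle now applies to $k(t)$ and to $I_1,\dots,I_4$. It
then applies to $e^+$ and $t^+$, and to $m$, $\tau^+$, $X^+$, $Y^+$ and
$h^+$ as given by~\eqref{eq:update}. All these have cost $CW$.

Finally, flip the $p_v$-coin and, only if it shows heads, flip an
$(m_v/2)$-coin. By Lemma~\ref{lem:coin}, the latter takes $CW$ steps on
average. The conjunction is a $(p_v^+/2)$-coin that takes $Cp_vW$ steps
on average. Since $p_v^+\le1-\theta/2$, Theorem~\ref{th:huber} doubles
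its bias at the expense of a constant factor. As $p_v\le2p_v^+$, we
obtain a $p_v^+$-coin in $Cp_v^+W$ steps on average.
\end{proof}

\subsection{Fluctuations among siblings}

We keep the notation above. For a function $e$, set
\[
N_v(e)=\Phi_v(y+e)-\Phi_v\big(y+(Pe)_v\One\big)\,,\qquad
\cR(e)=\Phi^{\gamma'}(y+e)-(y+e)\,.
\]
The true residual $\cR$ and the scalar residual are related by
\begin{equation}\label{eq:split}
\cR(e)=M_{\gamma'}(e)+(1-\gamma')N(e)\,.
\end{equation}
Define
\[
\sigma_v=\sqrt{\kappa_v(y)+\gamma}\,,\qquad
\Loc a_v=\big(\Var_v(a)+\sigma_v^2\Norm a^2\big)^{1/2}\,.
\]
In this subsection, $e$ always satisfies $\Norm e\le C_3\sqrt\gamma$,
where $C_3$ is one plus the constant in the bound on $\Norm{e^0}$ in
Lemma~\ref{lem:scalar}. Since $\sqrt{\kappa_v}$ is Lipschitz, we then
have
\begin{equation}\label{eq:sigma}
c\,\sigma_v^2\le\kappa_v(y+e)+\gamma\le C\sigma_v^2\,.
\end{equation}

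\begin{lemma}\label{lem:bilinear}
For every function $a$, we have
$|DN_v(e)[a]|\le C\Loc e_v\Loc a_v+2\gamma^2\Norm a$.
\end{lemma}

\begin{proof}
Write $t=(Pe)_v$ and $\bar a=(Pa)_v$, and let $\tilde e=e-t\One$ and
$\tilde a=a-\bar a\One$. By~\eqref{eq:lower}, $P_v$ gives each child
probability at least $c/d$. Hence $\Norm{\tilde e}_v\le C\Loc e_v$ and
$\Norm{\tilde a}_v\le C\Loc a_v$. We have
\[
DN_v(e)[a]=\big(\kappa_v(y+e)-\kappa_v(y+t\One)\big)\bar a
+D\Phi_v(y+e)[\tilde a]\,.
\]
By Lemma~\ref{lem:smooth} and~\eqref{eq:sigma}, the first term is
$O(\sigma_v\Norm{\tilde e}_v\Norm a)$.

For the second term we use
$D^2\Phi_v[\One,\tilde a]=D\kappa_v[\tilde a]$. Moving from $y$ to
$y+t\One$, and then to $y+e$, we get
\[
D\Phi_v(y+e)[\tilde a]=D\Phi_v(y)[\tilde a]
+\int_0^tD\kappa_v(y+\xi\One)[\tilde a]\,d\xi
+O(\Norm{\tilde e}_v\Norm{\tilde a}_v)\,.
\]
The integral is $O(\Norm e\,\sigma_v\Norm{\tilde a}_v)$. Finally,
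\eqref{eq:kernel} gives $D\Phi_v(y)[\tilde a]=\nu(\hat a-\bar a)$,
where $\hat a$ is the uniform average of $a$ over the slots of $v$.
This is at most $2\gamma^2\Norm a$ in modulus.
\end{proof}

Let $t^0=Pe^0$ and $\Lambda=\gamma/\gamma'=\gamma^{-1/20}$. Define
\[
\rho=\gamma'+(1-\gamma')k(t^0)\,,\qquad La=a+(1-\rho)Pa\,,\qquad
\Gamma=\sum_{j\ge0}\big((1-\rho)P\big)^j\,.
\]
The sum is finite because the tree is finite, and $L$ is invertible for
the same reason. We measure residuals in the norm
$\Norm r_*=\Norm{\Gamma|r|}$. It is the largest expected sum of $|r|$
along a random branch killed at rate $\rho$. Since $\Gamma\rho\le1$, we
have
\[
\Norm r\le\Norm r_*\le\Norm r/\gamma'\,.
\]
By~\eqref{eq:sigma},
$\rho\ge(k(t^0)+\gamma)/(2\Lambda)\ge c\sigma^2/\Lambda$. As
$\sigma\ge\sqrt\gamma$, it follows that
\begin{equation}\label{eq:green}
\Norm{\sigma^2}_*\le C\Lambda\,,\qquad
\Norm\sigma_*\le C\Lambda/\sqrt\gamma\,.
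\end{equation}

\begin{lemma}\label{lem:energy}
For all functions $a$ and $b$, we have $\Norm a\le\Norm{La}_*$ and
\[
\big\|\Loc a\Loc b\big\|_*\le C\Lambda\Norm{La}_*\Norm{Lb}_*\,.
\]
\end{lemma}

\begin{proof}
Let $r=La$ and $K=\Norm r_*$. From $a=r-(1-\rho)Pa$ we get
$|a|\le\Gamma|r|\le K$. Multiply the same identity by $a$ and use
$2|a\,Pa|\le a^2+(Pa)^2$. This gives
$a^2\le2K|r|+(1-\rho)(Pa)^2$, that is,
\[
(1-\rho)\Var(a)\le2K|r|-\big(a^2-(1-\rho)P(a^2)\big)\,.
\]
Applying $\Gamma$, we obtain
$\Gamma\big((1-\rho)\Var(a)\big)\le2K^2-a^2$. Also
$\Gamma(\rho\Var(a))\le K^2$. Together with~\eqref{eq:green}, this
yields $\Norm{\Loc a^2}_*\le C\Lambda K^2$. The Cauchy--Schwarz
inequality gives the claim.
\end{proof}

We can now carry out the step announced in the outline.

\begin{proposition}\label{prop:block}
Let $\gamma\le\gamma_0$, and let $y$ be $\gamma$-good and of cost $T$.
Then there is a $\gamma^{21/20}$-good function $y'$ of cost
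$\gamma^{-C}T$ such that $\Norm{y'-y}\le C\sqrt\gamma$.
\end{proposition}

\begin{proof}
We first bound $Le^0$. Both $M_{\gamma'}(e^0)$ and $M_\gamma(0)$ are at
most $\gamma^2$ in modulus, and $1-\rho=-(1-\gamma')g'(t^0)$.
Subtracting the two residuals, we get
\[
Le^0=(1-\gamma')\big(g(t^0)-g(0)-g'(t^0)t^0\big)
+(\gamma-\gamma')g(0)+O(\gamma^2)\,.
\]
By~\eqref{eq:scalar} and~\eqref{eq:sigma}, $|g(0)|$ and $|g''|$ are at
most $C\sigma$ on the range concerned. Hence $|Le^0|\le C\gamma\sigma$,
and \eqref{eq:green} gives $\Norm{Le^0}_*\le C\Lambda\sqrt\gamma$.

Next, $N(e^0)=\int_0^1DN(\xi e^0)[e^0]\,d\xi$. By
Lemmas~\ref{lem:bilinear} and~\ref{lem:energy} and
Equation~\eqref{eq:split},
\begin{equation}\label{eq:start}
\Norm{\cR(e^0)}_*\le C\Lambda^3\gamma+C\gamma^2/\gamma'
\le C\gamma^{0.85}\le\tfrac12\gamma^{0.8}\,.
\end{equation}

Consider the convex set
$\mathcal B=\{e:\Norm{L(e-e^0)}_*\le\gamma^{0.8}\}$. Its elements
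satisfy
\[
\Norm{e-e^0}\le\gamma^{0.8}\,,\qquad\Norm e\le C_3\sqrt\gamma\,,\qquad
\Norm{Le}_*\le C\Lambda\sqrt\gamma\,.
\]
Differentiating~\eqref{eq:split} gives
\[
D\cR(e)[a]+La=(1-\gamma')\Big(DN(e)[a]+\big(k(Pe)-k(t^0)\big)Pa\Big)\,.
\]
For $e\in\mathcal B$ we have $|k(Pe)-k(t^0)|\le C\sigma\gamma^{0.8}$.
The same two lemmas and~\eqref{eq:green} therefore give
\begin{equation}\label{eq:contract}
\Norm{D\cR(e)[a]+La}_*
\le C\Big(\Lambda^2\sqrt\gamma+\frac{\gamma^2}{\gamma'}
+\Lambda\gamma^{0.3}\Big)\Norm{La}_*
\le\gamma^{0.2}\Norm{La}_*\,.
\end{equation}

Define $e^{i+1}=e^i+a^i$ with $a^i=L^{-1}\cR(e^i)$. Then
\[
\cR(e^{i+1})=\int_0^1\big(D\cR(e^i+\xi a^i)[a^i]+La^i\big)\,d\xi\,.
\]
By~\eqref{eq:start}, \eqref{eq:contract} and induction, all the $e^i$
lie in $\mathcal B$, and
$\Norm{\cR(e^i)}_*\le\frac12\gamma^{0.8+0.2i}$. We take $y'=y+e^7$. Its
residual is at most $\gamma^{2.2}\le\gamma'^2$, and
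$\Norm{y'-y}\le C_3\sqrt\gamma$.

By Lemma~\ref{lem:scalar} and the closure principle, $e^0$ and $\rho$
have cost $\gamma^{-C}T$. The cost of $\cR(e^i)$ is at most a constant
times that of $y$ and $e^i$. By Lemma~\ref{lem:linear} with
$\eta=\gamma'$, each of the seven steps multiplies the cost by
$\gamma^{-C}$.
\end{proof}

\subsection{Estimating marginals and the free energy}\label{sec:inference}

We now allow any $\lambda\in(0,\lambda_c]$.

\begin{proposition}\label{prop:approx}
For $0<\varepsilon\le1/2$, there is a function $y$ with
$x\le y\le x+\varepsilon$ that has an estimator bounded by $C$ and never
taking more than $\varepsilon^{-C}$ steps.
\end{proposition}

\begin{proof}
We first find, for any $0<\xi\le1/2$, a function of cost $\xi^{-C}$
within distance $\xi$ of $x$.

If $\lambda<\lambda_c/2$, then $\Phi$ is $(1-c_1/2)$-Lipschitz. We apply
it $O(\log(1/\xi))$ times to $0$, and each application multiplies the
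cost by a constant.

Assume now that $\lambda\ge\lambda_c/2$. A constant number of
applications of $\Phi^{\gamma_0}$ to $0$ gives a $\gamma_0$-good
function $y^0$ of constant cost. Proposition~\ref{prop:block} then gives
$\gamma_j$-good functions $y^j$, where
$\gamma_{j+1}=\gamma_j^{21/20}$, such that
$\Norm{y^{j+1}-y^j}\le C\sqrt{\gamma_j}$. This sequence converges. Its
limit is a fixed point of $\Phi$, and so equals $x$. Therefore
$\Norm{y^j-x}\le C\sqrt{\gamma_j}$. The cost of $y^j$ is at most
$C\prod_{i<j}\gamma_i^{-C}\le\gamma_j^{-C}$. We stop at the first $j$
for which the error bound is at most $\xi$; then $\gamma_j\ge c\,\xi^3$.

In both cases, let $T$ be the resulting cost. Abort the estimator after
$T/\xi$ steps, with output $0$. By Markov's inequality this changes the
mean by at most $B_0\xi$. Add the constant $(B_0+1)\xi$ to the output,
and take $\xi=\varepsilon/(2B_0+2)$.
\end{proof}

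\begin{theorem}\label{th:inference}
There is an absolute constant $C$ with the following property. Let
$\Delta\ge3$, $0<\lambda\le\lambda_c$ and $0<\varepsilon\le1/2$. For
every graph $G$ of maximum degree at most $\Delta$ and every vertex $v$,
each of $\pi(G,v)$ and $\ln Z(G)$ can be estimated within a factor
$1\pm\varepsilon$, with probability at least $3/4$, using at most
$\varepsilon^{-C}$ probes and steps.
\end{theorem}

\begin{proof}
Take $y$ as in Proposition~\ref{prop:approx}, with accuracy
$c\varepsilon$ for a small enough $c$. Then $S_o(y)$ has cost
$\varepsilon^{-C}$, and $|S_o(y)-S_o(x)|\le C\Norm{y-x}$. The quantity
$\ln\pi(G,v)$ is a $2$-Lipschitz function of $S_o(x)$. So the average of
$C\varepsilon^{-2}$ estimates of $S_o(y)$ gives the marginal to the
required accuracy with probability $7/8$.

For the partition function, let $o_i$ be the root of the tree for the
vertex $i$ in the subgraph induced by $\{i,\dots,n\}$. Removing the
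vertices one at a time, we get
\[
\frac{\ln Z(G)}{\lambda n}=\frac1n\sum_{i=1}^nf(S_{o_i}(x))\,,\qquad
f(s)=\frac{\ln(1+\lambda e^{-2s})}\lambda\,.
\]
The function $f$ is $2$-Lipschitz on $[0,\infty)$ and at least $c$ on
$[0,6]$. For $|\operatorname{Im}s|\le1/2$ it is analytic, with
$|f(s)|\le e^{-2\operatorname{Re}s}$. So $f(S_{o_i}(y))$ has cost
$\varepsilon^{-C}$. We average $C\varepsilon^{-2}$ estimates of it, each
with a fresh uniform $i$.

Both procedures take $\varepsilon^{-C}$ steps on average. We abort them
after eight times this bound, which loses probability at most $1/8$. A
run of $K$ steps stays at depth at most $K$, so it makes at most
$K(K+1)$ probes.
\end{proof}

\begin{remark}
Since $\ln Z(G)\le\lambda n$, the theorem also approximates $Z(G)$
within a factor $e^{\pm\varepsilon}$ with
$((2+\lambda n)/\varepsilon)^C$ probes and steps. At $\lambda_c$,
polynomial-time approximation was known through Markov
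chains~\cite{CCYZ24}. Here it follows from the tree recursion alone.
\end{remark}

\section{Application to exact sampling}

\subsection{The sampler}

Once $x$ is known approximately, the remaining error satisfies an almost
linear equation whose coefficients have total mass below $1$. As in the
recursive samplers of~\cite{AJ22,LWY25}, the cost is then governed by a
subcritical branching process.

\begin{theorem}\label{th:sampler}
There is an absolute constant $C$ with the following property. Let
$\Delta\ge3$ and $\lambda=(1-\delta)\lambda_c$ with $0<\delta<1$. There
is an algorithm that, given a graph of maximum degree at most $\Delta$,
an induced subgraph $H$ and a vertex $v_0$ of $H$, outputs a
$\pi(H,v_0)$-coin. On average it makes at most $\lambda(2/\delta)^C$
probes and takes $O(1+\lambda(2/\delta)^C)$ steps.
\end{theorem}

\begin{proof}
Let $\eta=c_1\delta/8$, and let $\varepsilon=\eta/K^2$ for an absolute
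constant $K\ge1$ specified below. Take $y$ from
Proposition~\ref{prop:approx} with accuracy $\varepsilon\eta/4$. Its
estimator never takes more than $T=(2/\delta)^C$ steps.

Set $z=(x-y)/\varepsilon$. Taylor's formula for
$x_v=\Phi_v(y+\varepsilon z)$ reads
\[
z_v=b_v-\sum_{u\prec v}w_{vu}(y)\,z_u+\varepsilon Q_v\,,
\]
where
\[
b_v=\frac{\Phi_v(y)-y_v}\varepsilon\,,\qquad
Q_v=\int_0^1(1-\xi)\,D^2\Phi_v(y+\xi\varepsilon z)[z,z]\,d\xi\,.
\]
We have $|b_v|\le2\Norm{y-x}/\varepsilon\le\eta/2$. By
Lemma~\ref{lem:margin}, the number $A_v=\sum_uw_{vu}(y)$ lies in
$[0,1-8\eta]$. Let $P$ be the kernel~\eqref{eq:kernel} for $y$ and
$\nu=\eta$, and let $\hat z_v$ be the uniform average of $z$ over the
slots of $v$. Then
\begin{equation}\label{eq:exact}
z_v=b_v+\eta\hat z_v+\varepsilon Q_v-(A_v+\eta)(Pz)_v\,.
\end{equation}

Suppose that $z$ has estimators bounded by $1$ at the children of $v$.
By the closure principle, $Q_v$ then has an estimator that is bounded by
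an absolute constant $K$ and makes at most $K$ calls to them on average.
This $K$ is the same for all $\varepsilon\le1$, and it is the one used
above.

We estimate $z_v$ by choosing one of the following branches. The output
is $0$ with the remaining probability, and a recursive call at an empty
slot returns $0$.
\begin{itemize}
\item With probability $\eta$, output an estimate in $[-1,1]$ of
  $b_v/\eta$, given by Lemma~\ref{lem:coin}.
\item With probability $\eta$, output a recursive estimate of $z$ at a
  uniform slot.
\item With probability $\varepsilon K\le\eta$, output $1/K$ times an
  estimate of $Q_v$.
\item With probability $1-3\eta$, flip a coin of bias
  $(A_v+\eta)/(1-3\eta)\in[\eta,1-4\eta]$, given by
  Lemma~\ref{lem:coin}. On tails, output $0$. On heads, draw a slot
  from $P_v$ and output the opposite of a recursive estimate there.
\end{itemize}
By~\eqref{eq:exact} and induction on the height, the output lies in
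$[-1,1]$ and has mean $z_v$. The expected number of recursive calls is
at most
\[
\eta+\varepsilon K^2+A_v+\eta\le1-5\eta\,.
\]
Apart from these, a call takes $(2/\delta)^C$ steps on average. For a
call at depth $j$, these steps take place at depth at most $j+T+1$.
Hence an estimate of $x_u=y_u+\varepsilon z_u$ at a child $u$ of the
root needs, on average, at most
\[
\sum_{j\ge1}(1-5\eta)^{j-1}(2/\delta)^C(j+T+2)\le(2/\delta)^C
\]
probes and steps.

Finally, let $q=\min(1,2\lambda)$. Then $\pi(H,v_0)=q\,f(S_o(x))$, where
\[
f(s)=\frac{\lambda e^{-2s}}{q\,(1+\lambda e^{-2s})}\,.
\]
On $[0,6]$ we have $c\le f\le4/5$. For $|\operatorname{Im}s|\le1/2$, the
function $f$ is analytic, with $|f(s)|\le4e^{-2\operatorname{Re}s}$. By
the closure principle and Lemma~\ref{lem:coin}, an $f(S_o(x))$-coin
needs $C$ estimates of $x$ on average. The algorithm outputs such a coin
with probability $q$. Otherwise it outputs $0$ without probing the
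graph.
\end{proof}

\begin{remark}
An adjacency probe can be replaced by $\Delta$ neighbour probes. Since
$\lambda\Delta\le12$, the sampler then makes $(2/\delta)^C$ neighbour
probes on average, still independently of $\Delta$.
\end{remark}

\begin{corollary}
The spins of any $m$ adaptively chosen vertices can be sampled from
their exact joint law with $O\big(m(1+\lambda(2/\delta)^C)\big)$ probes
and steps on average. In particular, taking $m=n$ gives an exact sample
of the whole model.
\end{corollary}

\begin{proof}
Conditioning a vertex to be unoccupied removes it from the graph.
Conditioning it to be occupied also removes its neighbours, which are
then unoccupied. We keep a table of the removed vertices and their
spins, and apply Theorem~\ref{th:sampler} to the remaining graph.
Listing the neighbours takes at most $\Delta$ probes. It happens with
probability at most $\lambda\le12/\Delta$ at each query.
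\end{proof}

\subsection{A lower bound}

The sensitivity of an output probability to the input is bounded by the
expected number of accesses to that input. A differential form of this
principle for probabilistic programs is proved in~\cite{Ehr19}. We use a
discrete form, which follows from a coupling.

\begin{theorem}\label{th:lower}
Let $\lambda=(1-\delta)\lambda_c$ with $0\le\delta\le1/2$. Suppose that
an algorithm outputs a $\pi(G,v)$-coin with at most $K$ probes on
average, for all graphs $G$ of maximum degree at most $\Delta$ and all
vertices $v$. Then $\delta>0$ and $K\ge c\lambda/\delta$.
\end{theorem}

\begin{proof}
Let $G$ be a complete $d$-ary tree with root $v$. For a vertex
$u\neq v$, let $G^u$ be obtained by deleting the edges from $u$ to its
children. For a given probe, there are at most two vertices $u$ for
which the answers in $G$ and $G^u$ differ. Run the algorithm on $G$ and
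on $G^u$ with the same randomness. The outputs agree unless the run on
$G$ makes a probe whose answer differs in $G^u$. Hence
\begin{equation}\label{eq:influence}
\sum_u|\pi(G,v)-\pi(G^u,v)|\le2K\,.
\end{equation}

Let the height of $G$ tend to infinity. Since $\lambda\le\lambda_c$, the
odds computed by the tree recursion at any fixed depth converge to the
solution $R$ of $R=\lambda(1+R)^{-d}$~\cite{Kel85}. Put $t=R/(1+R)$.
Then $t/(1-t)^{d+1}=\lambda$. The left side increases with $t$, and is
at most $\lambda$ at $t=(1-\delta)/d$. So $dt\ge1-\delta$.

Let $u$ have depth $j$. For $i\le j$, let $\ell_i$ be the limiting
absolute difference between $G$ and $G^u$ in the logarithm of the odds
at the ancestor of $u$ of depth $i$. We have
$\ell_j=d\ln(1+R)\in[dt,8]$. All odds are at most $4$, so the mean value
theorem for $\xi\mapsto\ln(1+e^\xi)$ gives
\[
t\,e^{-\ell_i}\ell_i\le\ell_{i-1}\le\tfrac45\ell_i\,.
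\]
Thus $\sum_i\ell_i\le40$, and $\ell_0\ge e^{-40}\,t^j\cdot dt$. The
marginal at the root therefore changes by at least $c\,t^{j+1}\cdot dt$.
There are $d^j$ vertices of depth $j$. So~\eqref{eq:influence} yields
\[
2K\ge c\,t\sum_{j\ge1}(dt)^{j+1}\ge\frac cd\sum_{j\ge1}(1-\delta)^{j+1}\,.
\]
This sum diverges if $\delta=0$. Otherwise the right side is at least
$c\lambda/\delta$, because $\lambda\le8/d$.
\end{proof}

\section{Conclusion}

For $0<\delta\le1/2$, the optimal expected number of probes needed to
sample one hard-core spin lies between $c\lambda/\delta$ and
$\lambda(2/\delta)^C$, uniformly in the degree. At the threshold, exact
local sampling has unbounded expected cost, while approximate local
inference remains polynomial in the inverse accuracy.

We have not determined the best exponent. Ours is large, mainly because
each move in Lemma~\ref{lem:scalar} goes through several Bernoulli
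factories. The algorithms are also randomized in an essential way, and
give no deterministic approximation scheme at $\lambda_c$.

\end{document}
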